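# A square-root law for low-rank convex maximization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $r$-dimensional projection of a totally unimodular 0/1 polytope in $\mathbb R^m$ has at most $2^{O(\sqrt{rm}\log^{3/2}m)}$ faces. The exponent is optimal up to the logarithmic factor. We prove square-root bounds for matroid intersection and for matchings in general graphs as well. In particular, planar shadows of the $n\times n$ Birkhoff polytope have $2^{O(\sqrt n\log^{3/2}n)}$ vertices. The previous bound was $2^{O(n)}$, and a square-root exponent was known only under the $\tau$-conjecture for Newton polygons. These bounds give exact subexponential algorithms for low-rank convex maximization over all these polytopes, with weights encoded in binary.

## 1. Introduction

Let $P\subseteq\mathbb R^m$ be a polytope with integer vertices, $W$ an $r\times m$ matrix, and $f$ a convex function. The problem

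$$\max\{f(Wx):x\in P\}\tag{1}$$

attains its optimum at a vertex of the *shadow* $WP$. Let $N_r(P)$ be the largest number of nonempty faces of $WP$ over all real $r\times m$ matrices $W$. In particular, $N_2(P)$ bounds the number of breakpoints of any parametric problem $\min_{x\in P}(a+\lambda b)\cdot x$.

### Previous results

For fixed $r$, problem (1) is polynomially solvable over matroids (Onn [16]), over polytopes with few edge directions (Onn and Rothblum [17]), and over comonotone 0/1 sets (Han, Li and Li [11]).

The edge-direction method already fails for bipartite matching [3]. For that problem and for matroid intersection, the algorithms of Berstein, Lee, Onn and Weismantel [2, 3] are polynomial when $W$ is written in unary.

For the Birkhoff polytope $B_n$, the perfect matching polytope of $K_{n,n}$, Hrubeš and Yehudayoff [12] give

$$2^{\Omega(\log^2 n)}\le N_2(B_n)\le 2^{O(n)}$$

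and ask for the true order. The lower bound comes from parametric shortest paths (Carstensen; see [15]). They also observe that the $\tau$-conjecture for Newton polygons [13], which implies $\mathsf{VP}\ne\mathsf{VNP}$, would give the bound $2^{\sqrt n\,\mathrm{polylog}\,n}$.

General 0/1 polytopes can have planar shadows with $2^{\Omega(m)}$ vertices [14]. Carstensen [4] constructed network problems with $2^{\Omega(\sqrt m)}$ breakpoints. I know of no earlier unconditional subexponential upper bound for any of the classes below.

### New results

Logarithms are in base 2 and implied constants are absolute. TU means totally unimodular.

**Theorem 1.** *Let $r,U\ge1$ and $m,n\ge2$ be integers.*

*(a) Let $P=\{x\in\mathbb R^m:Ax\le b,\ 0\le x\le u\}$, where $A$ is TU of rank at most $n$, the vectors $b,u$ are integral, and all $u_i\le U$. Then*
$$N_r(P)\le (mU)^{O(\sqrt{rn\log n}\,+\,r\log n)}.$$

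*(b) The same bound, with $U=1$, holds for the polytope of common independent sets, or of common bases, of two matroids of rank at most $n$ on $m$ elements.*

*(c) The matching and perfect matching polytopes of any $n$-vertex graph satisfy*
$$N_r(P)\le n^{O(\sqrt{rn}\log^{3/2}n\,+\,r\log n)}.$$

Part (a) gives $N_r(B_n)\le2^{O(\sqrt n\log^{3/2}n)}$ for every fixed $r$.

It also gives $N_r(P)\le2^{O(\sqrt{rm}\log^{3/2}m)}$ for every TU 0/1 polytope. For $r>m/\log m$, use the trivial bound $(m+2)^m$ on the number of faces, which follows from the integer representatives in Section 2.

**Theorem 2.** *Let $P$ be as in Theorem 1, with matroids given by independence oracles, and let $N$ be the corresponding bound. Let $W$ be rational and $f$ be given by a value oracle. Then (1) can be solved deterministically in time polynomial in $N$ and the binary input length.*

**Theorem 3.** *For $2\le r\le m/2$, some TU 0/1 polytope in $\mathbb R^m$ has a shadow in $\mathbb R^r$ with $2^{\Omega(\sqrt{rm})}$ vertices. On this instance, every deterministic algorithm for (1) needs $2^{\Omega(\sqrt{rm})}$ oracle calls.*

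*For $r=2$, problem (1) over TU 0/1 polytopes is NP-hard for a polynomial-time computable family of convex functions. Under the Exponential Time Hypothesis (ETH), it has no algorithm running in time $2^{o(\sqrt m)}$ times a polynomial in the input length.*

Thus rank-$r$ convex maximization over TU 0/1 polytopes has complexity $2^{\widetilde\Theta(\sqrt{rm})}$ in the value-oracle model. Theorem 1 is the main contribution. Theorem 3 is a variant of Carstensen's construction, included to show that the upper bound is tight.

### Method

For a comonotone set, the ordering of the cost coefficients determines a short list of candidate optima [11]. We use more information: the approximate ratios between all signed sums of at most $\ell$ cost coefficients.

In an $r$-dimensional space of costs, this information takes $m^{O(r\ell)}$ values. We show that each value is compatible with only $2^{\widetilde O(n/\ell)}$ optimal faces. Taking $\ell\approx\sqrt{n/r}$ gives the theorem.

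Section 2 proves a general counting theorem, and Sections 3 and 4 verify its hypothesis. Both verifications use the greedy rule for graph spanners [1]. Short circuits play a related role in the isolation arguments of [8, 10].

We use two elementary facts. Taking a linear image of $P$ does not increase $N_r$. Also, $N_r(F)\le N_{r+1}(P)$ for every face $F$ of $P$: append to $W$ a row exposing $F$.

## 2. The counting theorem

Let $P\subseteq[0,U]^m$ have integer vertices. Call an integer vector $z$ *short* if $\|z\|_1\le\ell$.

**Definition.** Let $\ell,q$ be positive integers. The polytope $P$ has *$(\ell,d,q)$-certificates* if, for every $w\in\mathbb R^m$, there are a vertex $x_w$ minimizing $w$ and a linear subspace $T_w$ of dimension at most $d$ with the following property. Every vertex $x$ has a decomposition

$$x-x_w=t+z_1+\dots+z_k,\qquad t\in T_w,\quad k\le q,$$

where each $z_i$ is short and

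$$|w\cdot z_i|\le q\,w\cdot(x-x_w).$$

The subspace $T_w$ may depend arbitrarily on $w$. We never need to count these subspaces.

**Theorem 4.** *If $P$ has $(\ell,d,q)$-certificates, then $N_r(P)\le R^{O(r\ell+d)}$, where $R=2(m+1)(U+2q\ell)$.*

**Proof.** Put $K=R^5$. Call two costs *equivalent* if they give the same sign to every form

$$w\mapsto w\cdot(Kz-jz'),\qquad z,z'\text{ short},\quad j\in\mathbb Z,\ |j|\le K.$$

There are $h\le(2m+1)^{2\ell}(2K+1)$ such forms. The row space of $W$ therefore meets at most $(2h+1)^r=R^{O(r\ell)}$ classes. Every nonempty face of $WP$ is the image of the optimal face of some cost in that row space. So it suffices to prove that

$$\text{the costs in one class have at most }R^{16d}\text{ distinct optimal faces.}\tag{2}$$

Equivalent costs agree on the signs of the numbers $w\cdot z$ for short $z$, and on the ordering of their absolute values. Suppose two equivalent costs are scaled by positive factors so that $|w\cdot z'|=1$. Then their values on any short $z$ with $|w\cdot z|\le1$ differ by at most $1/K$.

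*Step 1: represent faces by integer points.* For each nonempty face $F$, choose $m+1$ vertices that affinely span it, with repetitions allowed. Let $p_F$ be their sum. Since $p_F/(m+1)$ lies in the relative interior of $F$, distinct faces give distinct points.

Fix a class. Let $X_1$ be the set of points $p_F$ for its optimal faces $F$. For each $p=p_F\in X_1$, choose a cost $w_p$ in the class whose optimal face is $F$. If $p'=p_{F'}$, then $w_p\cdot(p'-p)\ge0$, with equality only if $F'\subseteq F$.

Add the certificates, for the cost $w_p$, of the vertices forming $p'$. Subtract those of the vertices forming $p$. This gives

$$p'-p=t(p,p')+\sum_i z_i,\qquad |w_p\cdot z_i|\le R\,w_p\cdot(p'-p).\tag{3}$$

The sum contains at most $R$ short vectors. The vector $t(p,p')$ is integral, lies in $T_{w_p}$, and has sup-norm at most $R$.

Fix one decomposition (3) for each ordered pair of distinct points. For $X\subseteq X_1$, let $Z(X)$ be the set of short vectors used by pairs in $X$.

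*Step 2: separate the points by a functional that nearly vanishes on $Z(X)$.* The *width* of a functional on $X$ is its maximum minus its minimum. We claim that if $|X|\ge2$, some $\psi\in\mathbb R^m$ has width 1 on $X$ and satisfies

$$|\psi\cdot z|\le R^{-4}\qquad\text{for all }z\in Z(X).\tag{4}$$

Suppose first that the costs in the class vanish on $Z(X)$. Choose $p=p_F$ and $p'=p_{F'}$ in $X$ with $F'\not\subseteq F$. Then $w_p$ has positive width on $X$, and a multiple of it works.

Otherwise, choose $z^*\in Z(X)$ maximizing $|w\cdot z^*|$. One choice works for every cost in the class. Rescale each $w_p$, for $p\in X$, by a positive factor so that $|w_p\cdot z^*|=1$. This preserves (3).

Let $(p,p')$ be a pair in $X$ that uses $z^*$. Then

$$w_p\cdot(p'-p)\ge1/R,\qquad w_{p'}\cdot(p'-p)\le0.$$

So $w_p-w_{p'}$ has width at least $1/R$ on $X$. By equivalence, its absolute value on $Z(X)$ is at most $R^{-5}$. Dividing it by its width proves the claim.

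*Step 3: iterate.* Given $X_j$ with at least two points, let $\psi_j$ be the functional from Step 2. Cover its range on $X_j$ by $R^4$ intervals of length $R^{-4}$. Let $X_{j+1}$ consist of the points in the most populated interval.

Each step removes a point, so eventually $X_{k+1}=\{p^*\}$. Since $|X_1|\le R^{4k}$, it remains to show that $k\le4d$.

Choose $p_j\in X_j$ with $|\psi_j\cdot(p_j-p^*)|\ge1/2$, and put $t_j=t(p^*,p_j)$. All the $t_j$ lie in the single subspace $T=T_{w_{p^*}}$.

For $i\le j$, both $p_j$ and $p^*$ belong to $X_i$. Hence (3) and (4) give

$$|\psi_i\cdot(p_j-p^*-t_j)|\le R^{-3}.$$

For $i<j$, both points belong to $X_{i+1}$, so $|\psi_i\cdot(p_j-p^*)|\le R^{-4}$. Therefore

$$|\psi_j\cdot t_j|\ge\tfrac13,\qquad |\psi_i\cdot t_j|\le2R^{-3}\quad(i<j).\tag{5}$$

*Step 4: count integer points.* Let $d'=\dim T$ and $s=4d'+1$. Note that $s\le4m+1\le R$. Suppose $k\ge s$, and consider the $R^s$ sums

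$$\sum_{j=1}^s\gamma_jt_j,\qquad \gamma_j\in\{0,\dots,R-1\}.$$

They are distinct. Indeed, if two coefficient vectors first differ at index $i$, then by (5) the values of $\psi_i$ on the two sums differ by at least $1/3-2/R>0$.

These sums are integer points of $T$ with sup-norm at most $R^3$. Projection onto some $d'$ coordinates is injective on $T$, so there are at most $(2R^3+1)^{d'}\le R^{4d'}<R^s$ such points. This contradiction gives $k\le4d$ and proves (2). ∎

## 3. Totally unimodular systems and matroid intersection

Say that $P$ has *unimodular duals with $n$ rows* if the following holds for every cost $w$. There are a TU matrix $A$ with at most $n$ rows, a vertex $x_w$, and a vector $y$ such that, writing $\hat z=(z,Az)$,

$$w\cdot z=y\cdot\hat z\quad\text{for all }z,\qquad y_i(\hat x-\hat x_w)_i\ge0\quad\text{for all }x\in P\text{ and all }i.\tag{6}$$

The matrix $A$ may depend on $w$. By complementary slackness, (6) holds whenever some optimal dual solution uses only variable bounds and constraints whose rows belong to $A$.

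A *circuit* of a matrix is a minimal dependent set of columns. In a TU matrix, each circuit supports a kernel vector with entries in $\{0,\pm1\}$. We use the following theorem.

**Theorem (Gurjar, Thierauf and Vishnoi [10, Theorem 2.6]).** *If a TU matrix with $M\ge2$ columns has no circuit of size less than $g$, then it has at most $240M^5$ circuits of size less than $3g/2$.*

**Lemma 5.** *There is a constant $C$ such that the following holds for $n\ge2$ and $\ell\ge C\log n$. A TU matrix with at most $n$ rows and no circuit of size at most $\ell$ has nullity at most $Cn\log n/\ell$.*

**Proof.** First suppose there are at most $2n$ columns, and put $H=240(2n)^5$.

Suppose all circuits have size at least $g$, where $g\le2n$. At most $H$ circuits have size less than $3g/2$. In any family of circuits, some column lies in at least a $g/(2n)$ fraction of them. So greedily deleting at most $(2n/g)(1+\ln H)$ columns destroys all circuits of size less than $3g/2$.

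Do this for $g=\ell,\frac32\ell,\frac94\ell,\dots$ until no circuit remains. The number of deleted columns, and hence the original nullity, is at most

$$6n(1+\ln H)/\ell.$$

For large $C$, this is at most $Cn\log n/\ell$ and strictly less than $n$.

Any $2n$ columns have nullity at least $n$. So a matrix satisfying the hypothesis has fewer than $2n$ columns, and the case just treated is the only one. ∎

**Proposition 6.** *Suppose $P\subseteq[0,U]^m$ has integer vertices and unimodular duals with $n\ge2$ rows. For every integer $\ell\ge C\log n$, it has $(\ell,d,q)$-certificates with*
$$d=Cn\log n/\ell,\qquad q=\ell+(n+1)mU.$$

**Proof.** Fix $w$ and the data in (6). The vectors $\hat z$ form the kernel of the TU matrix $[A\;{-I}]$.

Scan its columns in nondecreasing order of $|y_i|$. Reject a column if it forms a circuit of size at most $\ell$ with previously kept columns. Otherwise keep it.

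The kept columns contain no circuit of size at most $\ell$. By Lemma 5, the subspace

$$T_w=\{z:\hat z_i=0\text{ for every rejected }i\}$$

has dimension at most $d$.

For each rejected $i$, its circuit gives a short vector $z^{(i)}$. The vector $\hat z^{(i)}$ has entry 1 in position $i$, and its other nonzero entries are $\pm1$ in previously kept positions. Thus $|w\cdot z^{(i)}|\le\ell|y_i|$.

Let $x$ be a vertex and $z=x-x_w$. Then

$$z-\sum_{i\text{ rejected}}\hat z_i\,z^{(i)}\in T_w.$$

The sum expands into at most $\|\hat z\|_1\le(n+1)mU$ vectors $\pm z^{(i)}$. If $\hat z_i\ne0$, then integrality and (6) give

$$|y_i|\le y_i\hat z_i\le w\cdot z.$$

So every short vector used has cost at most $\ell\,w\cdot z$ in absolute value. ∎

**Proof of Theorem 1(a) and (b).** We may assume $n\le m$.

In (a), Carathéodory's theorem gives an optimal dual solution supported on linearly independent constraints. At most $n$ of these are rows of $A$. So $P$ has unimodular duals with $n$ rows.

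In (b), consider first the common independent sets. Their polytope is described by nonnegativity and the two families of rank inequalities. Some optimal dual solution uses one chain of sets for each matroid, and the incidence matrix of two chains is TU [18, Section 41.4].

Replace each set by its closure in the corresponding matroid. This preserves dual feasibility and the dual objective value, and a chain of flats has at most $n+1$ members. So the polytope has unimodular duals with $2n+2$ rows. The common base polytope is one of its faces.

In both cases, apply Proposition 6 and Theorem 4 with $\ell=\Theta(\sqrt{n\log n/r}+\log n)$. Then $R=(mU)^{O(1)}$ and $r\ell+d=O(\sqrt{rn\log n}+r\log n)$. ∎

## 4. Matchings in general graphs

Odd-set constraints are not TU, so this case needs a different argument. We will write each $x-x_w$ as a sum of vectors of nonnegative cost, each close to the difference of two points from a small set.

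It suffices to treat perfect matchings of $K_n$ for even $n\ge4$. Perfect matching polytopes of subgraphs are faces of this polytope. The matching polytope of $G$ is a projection of the perfect matching polytope of two copies of $G$ with corresponding vertices joined.

We identify matchings with their incidence vectors, and write $e_{uv}$ for the unit vector of the edge $uv$.

### 4.1 Blossoms

Fix a cost $w$ and a vertex $o$. Let $V$ be the vertex set and $V'=V\setminus\{o\}$.

Edmonds' primal–dual algorithm [7], run on the odd complete graph on $V'$, produces a laminar family $\mathcal L$ and numbers $y_S$, for $S\in\mathcal L$, with these properties:

- The family contains $V'$ and all its singletons, and $y_S\ge0$ whenever $|S|>1$.
- For distinct $u,v\in V'$, the reduced cost $\bar w_{uv}=w_{uv}-\sum_{S:|S\cap\{u,v\}|=1}y_S$ is nonnegative.
- Each nonsingleton $S$ has an odd number $k_S\ge3$ of children. They are joined in a cycle by edges of reduced cost zero, the *cycle edges* of $S$.

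The last blossom is all of $V'$ because the algorithm stops only when no edge joins an outer node to another outer or unlabelled node. In a complete graph this leaves a single node.

For $v\in S$, define a matching $M_v^S$ covering $S\setminus\{v\}$ recursively. For a singleton it is empty. Otherwise, take the cycle edges that pair up the children not containing $v$. In each of those children, recurse with the endpoint of the chosen edge. In the child containing $v$, recurse with $v$. Put $M_v=M_v^{V'}$.

By construction, $M_v$ consists of cycle edges. It has one edge leaving $S$ if $v\notin S$, and none if $v\in S$. For $v\in S$, its part inside $S$ is $M_v^S$ and its part outside $S$ does not depend on $v$. In particular,

$$\|M_u-M_v\|_1\le|S|-1\qquad(u,v\in S).\tag{7}$$

For a cycle edge $uv$ of $S$, put

$$B_S=e_{uv}+M_u+M_v.\tag{8}$$

This vector does not depend on the chosen cycle edge. Indeed, $e_{uv}+M_u^S+M_v^S$ is the sum of all cycle edges of $S$, together with the recursive matching of a child at each end of each such edge. The costs of the vectors $e_{uv}+M_u+M_v$ were used by Cygan, Gabow and Sankowski [6] to recover blossoms.

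Write $u\vee v$ for the smallest member of $\mathcal L$ containing $u$ and $v$. Put $Y=\sum_Sy_S$ and $h(S)=\sum_{S'\supseteq S}y_{S'}$. Then $w\cdot M_v=Y-h(\{v\})$, and so

$$w\cdot(e_{uv}+M_u+M_v)=\bar w_{uv}+2Y-2h(u\vee v).$$

In particular, $w\cdot B_S=2Y-2h(S)$. It follows that

$$w\cdot(e_{uv}+M_u+M_v-B_{u\vee v})\ge0,\qquad w\cdot(B_{S'}-B_S)\ge0\quad(S\subseteq S'),\tag{9}$$

where $S$ and $S'$ are nonsingletons.

### 4.2 Generators

For each nonsingleton set, call one largest child *heavy* and the other children *light*. Say that $S$ is *light for $u$* if $u$ lies in a light child of $S$. Define

$$\mathcal N=\{M_u:u\in V'\}\cup\{B_S-M_u:S\text{ is light for }u\}.$$

Choose $b$ minimizing $w\cdot(e_{ob}+M_b)$, and put $x_w=e_{ob}+M_b$. A *generator* is a vector of one of three types:

1. $(e_{oa}-e_{ob})+M_a-M_b$, where $a\in V'$.
2. $e_{uv}+M_v-(B_S-M_u)$, where $S$ is light for $u$ and $S\subseteq u\vee v$.
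3. $(B_{S'}-M_u)-(B_S-M_u)$, where $S\subset S'$ are both light for $u$.

Every generator has nonnegative cost, by (9) and the choice of $b$. Every generator is the difference of two points of $\mathcal N$, plus an integer vector of $\ell_1$-norm at most 2.

**Lemma 7.** *For every perfect matching $x$, the vector $x-x_w$ is a sum of at most $n^2$ generators. In particular, $x_w$ is optimal.*

**Proof.** Let $oa$ be the edge of $x$ at $o$. Let $2s_S+1$ be the number of edges of $x$ leaving $S$. Thus $s_S=0$ for singletons and for $V'$. Write $S^+$ for the parent of $S$. We claim that

$$x=e_{oa}+M_a+\sum_{\substack{uv\in x\\u,v\ne o}}(e_{uv}+M_u+M_v-B_{u\vee v})+\sum_Ss_S(B_{S^+}-B_S),\tag{10}$$

where the last sum is over nonsingletons $S\ne V'$.

Let $n_S$ count the edges $uv$ of $x$ with $u\vee v=S$. Counting the edges that leave the children of $S$ gives

$$\sum_{S'\text{ child of }S}(2s_{S'}+1)=2n_S+2s_S+1.$$

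So the right side of (10) minus the left side equals

$$\sum_{v\in V'}M_v-\sum_{|S|>1}\frac{k_S-1}{2}B_S,$$

which does not depend on $x$. For $x=e_{oa}+M_a$, both sums in (10) vanish term by term. This proves (10).

Subtracting $x_w$ turns the first two terms of (10) into a generator of type 1. Each edge term is of type 2, because at least one endpoint lies in a light child of $u\vee v$. It remains to absorb the last sum.

Consider a maximal chain $S_0\subset\dots\subset S_p$ in which each set is the heavy child of the next. These chains partition $\mathcal L$, and $S_0$ is a singleton. Partition $V$ into layers

$$L_0=S_0,\qquad L_i=S_i\setminus S_{i-1}\quad(1\le i\le p),\qquad L_{p+1}=V\setminus S_p.$$

Only the first and last layers have odd size. After contracting the layers, we can therefore orient the edges of $x$ between layers as a path from $L_0$ to $L_{p+1}$ together with directed cycles. Exactly $s_{S_i}$ edges then enter $S_i$.

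Thus this chain's contribution to the last sum of (10) consists of one term $B_{S_j}-B_{S_i}$ for each edge directed from $v\in L_j$ to $u\in L_i$ with $j>i$. Here $S_{p+1}$ means $S_p^+$. No edge enters $S_0$ or $V'$, so all these terms are defined. Moreover, $S_i$ is light for $u$.

If $j=p+1$, then $S_j$ is also light for $u$, and the term is a generator of type 3.

If $j\le p$, then $u\vee v=S_j$. Add the term to the edge term of $uv$ in (10). The result is $e_{uv}+M_u+M_v-B_{S_i}$, which is of type 2. Each edge term is modified at most once, since $u\vee v$ belongs to only one chain.

There are fewer than $n$ chains and $n/2$ edges, so at most $n^2$ generators are used. ∎

**Lemma 8.** *The set $\mathcal N$ has a spanning tree of total $\ell_1$-length $O(n\log^2n)$.*

**Proof.** We first show that $\{M_u:u\in S\}$ can be connected with total length at most $2|S|\log|S|$.

Take three cyclically consecutive children $S_1,S_2,S_3$ of $S$. Let $up$ and $u'p'$ be the cycle edges with $u\in S_1$, $p,p'\in S_2$ and $u'\in S_3$. By (7) and (8),

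$$\|M_u-M_{u'}\|_1\le2+\|M_p-M_{p'}\|_1\le2|S_2|.$$

These links join children two steps apart. Since the number of children is odd, they form a single cycle on the children. Omit the link whose middle child is heavy. The rest connect all children, at a cost of at most twice the total size of the light children.

Recurse inside each child. A light set has at most half the size of its parent, so each vertex is charged at most $\log|S|$ times. This proves the bound.

Now start with the connection for $V'$. For each light set $S$, add the reflected copy $\{B_{S^+}-M_u:u\in S\}$, connected with length at most $2|S|\log|S|$. Attach this copy by a link of length 1, which exists by (8) applied to a cycle edge of $S^+$ with an endpoint in $S$. The light sets have total size at most $n\log n$, which proves the lemma. ∎

### 4.3 Proof of Theorem 1(c)

Let $\rho$ be a positive integer. Walking around the tree of Lemma 8, select

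$$\tau=O(1+n\log^2n/\rho)$$

points of $\mathcal N$, called *anchors*, so that every point of $\mathcal N$ is within $\ell_1$-distance $\rho$ of one. Note that $\tau\le|\mathcal N|\le n^2$.

Write each generator as $g=z_g+\alpha-\alpha'$, where $\alpha,\alpha'$ are anchors and $z_g$ is integral with $\|z_g\|_1\le2\rho+2$. Regard $g$ as an edge between $\alpha$ and $\alpha'$ in a multigraph, with loops allowed.

Put $\gamma=\lceil4\log n\rceil+2$. Scan the generators in nondecreasing order of cost. Keep one unless it closes a cycle of length at most $\gamma$ with previously kept generators.

A multigraph with $\tau$ nodes and at least $2\tau$ edges has a subgraph of minimum degree at least 3, and hence a cycle of length at most $2\log\tau+2$. So fewer than $2\tau$ generators are kept. Let $T_w$ be their span.

For a rejected generator $g$, take the signed sum around its cycle, giving $g$ coefficient $+1$. The anchors cancel. We obtain an integer vector $z$ with

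$$g-z\in T_w,\qquad\|z\|_1\le\gamma(2\rho+2),\qquad|w\cdot z|\le\gamma\,w\cdot g.$$

Generators have nonnegative cost, so each one in the decomposition of Lemma 7 satisfies $w\cdot g\le w\cdot(x-x_w)$. We therefore have certificates with

$$\ell=\gamma(2\rho+2),\qquad d=O(1+n\log^2n/\rho),\qquad q=n^2+\gamma.$$

Take $\rho=\lceil\sqrt{n\log n/r}\rceil$ and apply Theorem 4. ∎

## 5. The algorithm

**Proof of Theorem 2.** We enumerate the faces of $Q=WP$ by gift wrapping [5].

Linear optimization over $P$ takes polynomial time. Represent a face $G$ of $Q$ by vertices of $P$ whose images affinely span it. By the equivalence of optimization and separation [9], we can optimize in polynomial time over $G$ and over its polar, taken in its affine hull about a relative interior point.

We can therefore find one facet of $G$, which corresponds to a vertex of the polar. Given a ridge of $G$, we can also find the two facets containing it, which correspond to the ends of an edge of the polar.

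To list the facets of $G$, start with one facet, recursively list its facets, and cross each of these ridges. Continue until no new facet appears. This finds all facets because the graph of the polar is connected. Faces of dimension at most one are handled directly.

Store the answer for each face, identifying faces by their affine hulls. Then there are at most $N^3$ ridge crossings in total. Finally, evaluate $f$ at every vertex of $Q$ and return a vertex of $P$ that maps to a best one. ∎

## 6. The square root is necessary

**Proof of Theorem 3.** Define $P_k\subseteq[0,1]^{k(k+1)}$ using variables $x_{j\sigma}$ for $1\le j\le k$ and $y_{ij\sigma}$ for $1\le i<j\le k$, where $\sigma\in\{0,1\}$. The constraints are

$$y_{ij\sigma}\le x_{j\sigma},\qquad y_{ij\sigma}\le x_{i,1-\sigma}.$$

Each row has one entry $1$ and one entry $-1$, so the system is TU. With $K=2^{k+5}$, define the linear objective

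$$L_\lambda=\sum_{j=1}^kK^{k-j}\Big[(\lambda-2^k+2^{k-j})x_{j1}+(2^{k-j}-\lambda)x_{j0}+\sum_{i<j}2^{k-i}(y_{ij0}+y_{ij1})\Big].$$

Write $L_\lambda=a+\lambda b$.

For $\beta\in\{0,1\}^k$, put $\lambda_\beta=\frac12+\sum_j2^{k-j}\beta_j$. Let $v_\beta$ be the vertex with $x_{j1}=\beta_j$, $x_{j0}=1-\beta_j$ and $y_{ij\sigma}=x_{j\sigma}x_{i,1-\sigma}$.

*Claim: $L_{\lambda_\beta}$ is larger at $v_\beta$ than at every other vertex by at least $1/4$.*

Each $y$-coefficient is at least 1, so it suffices to consider vertices with $y_{ij\sigma}=x_{j\sigma}x_{i,1-\sigma}$. The $j$th bracket then equals

$$x_{j1}\Big(\lambda_\beta-2^{k-j}-\sum_{i<j}2^{k-i}(1-x_{i0})\Big)-x_{j0}\Big(\lambda_\beta-2^{k-j}-\sum_{i<j}2^{k-i}x_{i1}\Big),$$

which has absolute value at most $2^{k+1}$.

Let $j$ be the first index at which $(x_{j0},x_{j1})$ differs from its value in $v_\beta$. Earlier brackets are unchanged. In the $j$th bracket the two parentheses are equal. Their value is at least $1/2$ if $\beta_j=1$, and at most $-1/2$ otherwise. So this bracket loses at least $1/2$, and the total loss is at least

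$$K^{k-j}\Big(\frac12-\frac{2^{k+2}}{K-1}\Big)\ge\frac14.$$

This proves the claim.

*Vertices.* Take the product of $r-1$ copies of $P_k$. Let the rows of $W$ be the sum of the copies of $a$ and the $r-1$ individual copies of $b$. By the claim, the shadow has at least $2^{(r-1)k}$ vertices. Choose the largest $k$ with $(r-1)k(k+1)\le m$ and pad with unused variables. This gives $2^{\Omega(\sqrt{rm})}$ vertices.

*Oracle calls.* Let $q_1,\dots,q_N$ be the vertices of this shadow. Choose affine functions $h_i$ with $h_i(q_i)=1$ and $h_i(q_j)\le-1$ for $j\ne i$. Put

$$f_0=\max\Big\{0,\ \max_{i\ne j}\frac{h_i+h_j}{2}\Big\},\qquad f_i=\max\{f_0,h_i\}.$$

The function $f_0$ vanishes on the shadow, so the convex function $f_i$ is maximized there only at $q_i$. At any point of $\mathbb R^r$, at most one $f_i$ differs from $f_0$, since $h_i>f_0$ forces $h_i>h_j$ for all $j\ne i$. Answering queries according to $f_0$ therefore forces at least $N-1$ queries.

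*Hardness for $r=2$.* Take a 3-CNF formula with $k$ variables and $c\ge1$ clauses. For each clause and each of its at most seven satisfying assignments, add to $P_k$ a variable in $[0,1]$ bounded above by the corresponding variables $x_{j\sigma}$. The system remains TU. Let $s$ be the sum of the new variables.

Use the two linear forms $28c\,a+s$ and $b$, with objective

$$f(\xi,\eta)=\xi+28c\max_\beta\big(\lambda_\beta\eta-\varphi(\lambda_\beta)\big),\qquad\varphi(\lambda)=\max_{P_k}L_\lambda.$$

This function is convex. It is computable in polynomial time by binary search, because the maximand is concave in $\lambda$, the $\lambda_\beta$ form an arithmetic progression, and $\varphi$ is the value of a linear program.

At a vertex extending some $v_\beta$, the objective equals $s$. At every other vertex, the claim bounds it by $s-7c\le0$. So the optimum is the largest number of simultaneously satisfiable clauses, which proves NP-hardness.

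Under ETH, the sparsification lemma [19] rules out time $2^{o(k)}$ even when $c=O(k)$. In that case $m=O(k^2)$, which proves the last assertion. ∎

## 7. What remains open

For TU 0/1 polytopes, the exponent is now determined up to a polylogarithmic factor at every rank $2\le r\le m/2$. For matchings and matroid intersection it is not. In particular, the bounds for the Birkhoff polytope are now

$$2^{\Omega(\log^2n)}\le N_2(B_n)\le2^{O(\sqrt n\log^{3/2}n)}.$$

Theorem 3 shows that reducing the power of $n$ in the upper bound requires more than total unimodularity.
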